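\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Ad}{\mathsf{Ad}}
\newcommand{\ad}{\mathsf{ad}}
\newcommand{\Fr}{\mathsf{Fr}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The modular isomorphism problem for $p$-adic analytic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

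\begin{abstract}
Let $p$ be an odd prime and let $G$ be a $p$-adic analytic pro-$p$ group
with no non-trivial finite normal subgroup. We prove that $G$ is determined
among such groups by its completed group algebra $\bF_p[[G]]$. This solves
the modular isomorphism problem for all torsion-free analytic pro-$p$ groups
in odd characteristic. If every non-trivial conjugacy class of $G$ has
dimension at least two, then for any prime we show that each automorphism of
$\bF_p[[G]]$ is a group automorphism followed by an inner one. As examples, we
consider uniform groups, open subgroups of semisimple groups, and the
Heisenberg group.
\end{abstract}

\maketitle

\section{Introduction}

We fix a prime $p$, and by an \emph{analytic group} we mean a $p$-adic
analytic pro-$p$ group. The question whether a finite $p$-group can be
recovered from its group algebra over $\bF_p$ goes back to
Deskins~\cite{De} and Brauer~\cite{Br}. With $\bZ_p$ in place of $\bF_p$ it was
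answered positively by Roggenkamp and Scott~\cite{RS} and Weiss~\cite{We}.
Over $\bF_2$ it was answered negatively by Garc\'ia-Lucas, Margolis and del
R\'io~\cite{GMR}, and the analogue for restricted Lie algebras fails at every
prime~\cite{GM}. For odd $p$ it is open. The positive results, such as those
of Sandling~\cite{Sa} and Tuzzolo~\cite{Tu}, mostly concern groups of small
class or with a short Jennings series; see \cite{Ma,MS} for surveys.

Benson, Kessar and Linckelmann~\cite{BKL} describe blocks with a normal
defect group by first finding the associated graded algebra from the
Jennings--Quillen theorem, and then lifting its relations. For analytic groups
the first step retains very little. When $p$ is odd, every uniform group of
dimension $d$ gives a polynomial ring in $d$ variables~\cite[Chapter~7]{DDMS}.
The aim of this paper is to show that the lifted relations retain everything.

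\begin{theorem}\label{th:main}
Let $p$ be odd, and let $G$ and $H$ be analytic groups such that
$\bF_p[[G]]$ and $\bF_p[[H]]$ are isomorphic rings. If neither group has a
non-trivial finite normal subgroup, then $G\cong H$. In general, the quotients
of $G$ and $H$ by their largest finite normal subgroups are isomorphic.
\end{theorem}

There is no restriction on dimension, nilpotency class or derived length. We
are not aware of an earlier result of this generality. The closest in spirit
is the theorem of Campos, Petersen, Robert-Nicoud and Wierstra~\cite{CPRW}
that a nilpotent Lie algebra in characteristic zero is determined by its
enveloping algebra. We do not settle the problem for finite groups, about
which Theorem~\ref{th:main} says nothing.

For many groups we can describe all the isomorphisms.

\begin{theorem}\label{th:rigid}
Let $p$ be any prime, and let $G$ be an analytic group in which every
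non-trivial conjugacy class has dimension at least two. If $H$ is analytic,
then every isomorphism $\bF_p[[H]]\to\bF_p[[G]]$ is a group isomorphism
followed by conjugation with a unit. Moreover
$\Out(\bF_p[[G]])\cong\Out(G)$.
\end{theorem}

\begin{cor}\label{co:main}
Let $p$ be odd, and let $G$ and $H$ be non-isomorphic torsion-free analytic
groups.
\begin{enumerate}
\item[(i)] The categories of smooth representations of $G$ and $H$ over
$\bF_p$ are not equivalent.
\item[(ii)] There are open subgroups $G_0\le G$ and $H_0\le H$ such that
$\bF_p[G/U]\not\cong\bF_p[H/U']$ for all open normal subgroups $U$ of $G$ and
$U'$ of $H$ with $U\le G_0$ and $U'\le H_0$.
\end{enumerate}
\end{cor}

The proof has two parts. In Section~\ref{se:grading} we show that an
isomorphism of algebras can be made to respect the grading by $G/K$, where $K$
is a normal subgroup of class at most two. For this we encode gradings by
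diagonalisable derivations, a familiar device (see for instance \cite{BR}).
The obstructions come from conjugacy classes of dimension one, which are
analysed in Section~\ref{se:small}. Some of them are removed using the
integral logarithm of Oliver and Taylor~\cite{Ol}. The others are real, and
on $K$ the isomorphism need not be conjugate to one of groups. In
Section~\ref{se:cayley} we regard it as a bimodule, as in \cite{We}, and
replace this by a permutation bimodule. The tools are a logarithmic
derivative, set up in Section~\ref{se:log}, and the classical Cayley transform
for symplectic maps. Examples are given in Section~\ref{se:eg}.\bigskip

\noindent{\bf Notation.}
We write $k$ for an algebraic closure of $\bF_p$, $W$ for its ring of Witt
vectors, and $\Fr$ for the Frobenius map of either. For each $m$ we choose an
additive retraction $t\colon W/p^m\to\bZ/p^m$, and we also write $t$ for the
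induced maps $W\otimes N\to N$ when $N$ is abelian of exponent $p^m$.

For a profinite space $X$, we write $k[[X]]$ for the space of $k$-valued
measures on $X$. We put $\Omega(G)=k[[G]]$, with augmentation $\ep$, radical
$J$ and normalised unit group $U(\Omega(G))=1+J$. Its topology is the $J$-adic
one, so isomorphisms are continuous. Subgroups are closed, and derivations and
cocycles are continuous. The space of conjugacy classes of $G$ is $\cC(G)$,
and $[g,h]=ghg^{-1}h^{-1}$. A group has \emph{unique roots} if $x^p=y^p$
implies $x=y$. We use the basic theory of analytic groups from
\cite{DDMS,La}.

\section{The small elements}\label{se:small}

\begin{lemma}\label{le:orbits}
Let an analytic group $P$ act on a profinite space $X$, and let $j\ge0$. Then
$H^i(P,k[[X]])=0$ for all $i\le j$ if and only if every orbit has dimension
greater than $j$.
\end{lemma}

\begin{proof}
Let $U$ be an open normal uniform subgroup, of dimension $d$. A finite
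$p$-group has non-zero fixed points on any non-zero $k$-module. So by the
Hochschild--Serre spectral sequence, the lowest degree with non-zero
cohomology is the same for $P$ and for $U$.

By Lazard's theorem \cite[V.2.5.8]{La}, every subgroup of $U$ is a Poincar\'e
duality group whose cohomological dimension is its dimension. Hence
$H^i(U,k[[X]])$ is dual to $H^{d-i}(U,C(X,k))$, where $C(X,k)$ denotes locally
constant functions. For $x\in X$, the module $C(Ux,k)$ is the direct limit of
the summands $C(X',k)$ of $C(X,k)$, with $X'$ running over the invariant clopen
neighbourhoods of $x$. By compactness, $H^{d-i}(U,C(X,k))$ vanishes if and only
if $H^{d-i}(U,C(Ux,k))=H^{d-i}(U_x,k)$ vanishes for all $x$. This happens for
all $i\le j$ exactly when $\dim U_x<d-j$ for all $x$.
\end{proof}

In particular, if every finite orbit is a single point, then an invariant
measure is supported on the fixed points. If $P$ has unique roots then its
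finite conjugacy classes are central, so the centre of $\Omega(P)$ is
$\Omega(Z(P))$; compare Ardakov~\cite{Ar}. We also obtain a version of
Coleman's lemma~\cite{Co}.

\begin{lemma}\label{le:normaliser}
Let $G_2$ be an open normal subgroup of an analytic group $G_1$, and suppose
that every element of $G_1\setminus G_2$ has an infinite conjugacy class. Then
any unit of $\Omega(G_1)$ normalising $\Omega(G_2)$ lies in
$\Omega(G_2)^\times G_1$.
\end{lemma}

\begin{proof}
Write the unit as $u=\sum u_c$ according to the cosets $c$ of $G_2$. Then
$u_cx=(uxu^{-1})u_c$ for $x\in G_2$. Some $u_c$ is a unit. For $c'\ne c$ the
element $u_c^{-1}u_{c'}$ commutes with $G_2$ and is supported outside $G_2$. It
is zero by Lemma~\ref{le:orbits}.
\end{proof}

Let $G$ be analytic with Lie algebra $\fg$. We call $g\in G$ \emph{small} if its
conjugacy class has dimension at most one, that is, if $\Ad(g)-1$ has rank at
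most one on $\fg$. Let $R(G)$ be the normal subgroup generated by the small
elements.

\begin{prop}\label{pr:small}
Suppose that $p$ is odd and that $G$ has no non-trivial finite normal subgroup.
Put $R=R(G)$ and $\Delta=\ker(\Ad)$.
\begin{enumerate}
\item[(i)] The group $R$ has unique roots, and $\Delta$ is central in $R$.
\item[(ii)] There is a normal subgroup $K$ of $G$ of class at most two, with
$\Delta\le K\le R$ and $R/K\cong\bZ_p^\Lambda$ for a finite set $\Lambda$.
\item[(iii)] Let $G_1\le R$ be the preimage of
$\prod_{\ell\in\Lambda}p^{n_\ell}\bZ_p$, and fix $\ell\in\Lambda$. Then
$G_1=SC$, where $[S,C]=1$, $\Delta\le C$ and
$S=\langle\sigma\rangle\ltimes(\langle a\rangle\times\Delta)$. Here $a\in K$ has
infinite order, and
\[ \sigma a\sigma^{-1}=a^s\zeta\qquad\text{with}\quad
1\ne s\in1+p\bZ_p,\quad\zeta\in\Delta. \]
The $\ell$th coordinate vanishes on $C$ and maps $\sigma$ to $p^{n_\ell}$.
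\end{enumerate}
\end{prop}

\begin{proof}
The finitely generated group $\Delta$ is centralised by an open subgroup of
$G$, so its derived subgroup is finite by Schur's theorem. By the hypothesis on
$G$, it follows that $\Delta$ is abelian and torsion-free. The logarithm embeds
it in the centre of $\fg$.

For a line $\ell\subseteq\fg$, let $S_\ell$ be the group of all $g$ with
$(\Ad(g)-1)\fg\subseteq\ell$. Finitely many of these groups generate $R$. An
element $g\in S_\ell$ acts on $\ell$ by a scalar in $1+p\bZ_p$. As $p$ is odd,
$\Ad(g)=\exp(\ad\,x)$, where $x=p^{-n}\log g^{p^n}$ for large $n$, and
$[x,\fg]\subseteq\ell$. In particular $g$ centralises $\Delta$.

If $g'\in S_{\ell'}$ corresponds to $x'$ and $\ell'\ne\ell$, then
$[x,x']\in\ell\cap\ell'=0$. So $[g,g']\in\Delta$, and $g$ commutes with a
$p$-power of $g'$. Hence $[g,g']=1$. It follows that each element of $\Ad(R)$
has all its eigenvalues in $1+p\bZ_p$, and so is determined by its $p$th power.
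As $\Delta$ is central in $R$ and torsion-free, this proves (i).

Let $S_\ell^0$ be the kernel of the action of $S_\ell$ on $\ell$. Then
$\Ad(S_\ell^0)$ is abelian, so the product $K$ of all the $S_\ell^0$ has class
at most two. Let $\Lambda$ be the set of $\ell$ with $S_\ell\ne S^0_\ell$. Such a
line is the image of $\Ad(g)-1$ for some $g\in S_\ell$. For $\ell'\ne\ell$ it is
therefore preserved by $S_{\ell'}$, and hence fixed pointwise. The action on
these lines identifies $R/K$ with $\prod_{\ell\in\Lambda}S_\ell/S_\ell^0$, which
proves (ii).

For $g\in S_\ell\setminus S_\ell^0$, the derivation $\ad\,x$ is semisimple, with
one non-zero eigenspace $\ell$. So $\fg$ is the direct sum of the non-abelian
ideal $\mathbb{Q}_px+\ell$ and its centraliser. Consequently an element $y$
with $[y,\fg]\subseteq\ell$ and $[y,\ell]=0$ lies in $\ell+Z(\fg)$. Thus
$S_\ell^0/\Delta\cong\bZ_p$, and $S_\ell$ acts on this group as it does on
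$\ell$. For (iii), take $S=S_\ell\cap G_1$, and let $C$ be the product of
$\Delta$ and the groups $S_{\ell'}\cap G_1$ with $\ell'\ne\ell$.
\end{proof}

\section{The logarithms}\label{se:log}

In this section $p$ is odd. Let $N$ be a finite abelian $p$-group of exponent
$p^m$, and let $N[p^j]$ be the subgroup killed by $p^j$. Let
$\partial\colon WN\to WN\otimes_{\bZ}N$ be the derivation with
$\partial x=x\otimes x$ for $x\in N$. Let $\tau$ denote the coefficient of the
identity element, so that $\tau\partial=0$. For $u\in U(kN)$ with lift
$\tilde u\in WN$, put
\[ r(u)=\tau(\tilde u^{-1}\partial\tilde u)\in W\otimes N. \]
The right side is additive in $\tilde u$. It vanishes on $1+pWN$, where
$\tilde u^{-1}\partial\tilde u=\partial\log\tilde u$. So $r$ is a well defined
homomorphism. It commutes with the automorphisms of $N$, and $r(x)=1\otimes x$
for $x\in N$.

\begin{lemma}\label{le:r}
Let $I$ be the ideal of $kN$ generated by the $v-1$ with $v\in N[p]$.
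\begin{enumerate}
\item[(i)] For $v\in N[p]$ and $f\in kN$ we have
$r(1+(v-1)f)=\tau(f^p)\otimes v$. In particular $r(1+I^2)=0$.
\item[(ii)] The image of $r(\sum u_xx)$ in $k\otimes N/N[p^{m-1}]$ is
$\sum u_x^{p^m}\otimes x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift $f$ to $WN$ and put $y=v-1$. We must sum the terms
$(-1)^{i-1}\tau((yf)^{i-1}\partial(yf))$ for $i\ge1$. Those with $p\nmid i$
vanish, since $\tau\partial=0$. Suppose $p\mid i$. We have
$y^p\in py\,\bZ_p[v]$, so $y_i=y^i/i$ lies in $\bZ_p[v]$, and is divisible by $p$
if $i>p$. Also
\[ \tau(y^if^{i-1}\partial f)=\tau(y_i\,\partial(f^i))=-\tau(f^i\partial y_i). \]
So the term is $\pm\tau(f^i(y^{i-1}\partial y-\partial y_i))$. As
$p\otimes v=0$, this vanishes for $i>p$. For $i=p$ the sign is positive, and
\[ y^{p-1}\partial y=\sum_{j=0}^{p-1}v^j\otimes v,\qquad
\partial y_p=\sum_{j=1}^{p-1}v^j\otimes v. \]
This gives the formula in (i). The group $1+I^2$ is generated by the elements
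$1+(v-1)f$ with $f\in I$, and for these $f^p=0$.

For (ii), put $q=p^{m-1}$. Then
$u^q\equiv\prod_x(1+u_x^q(x^q-1))$ modulo $I^2$. So (i) gives
$q\,r(u)=\sum u_x^{p^m}\otimes x^q$.
\end{proof}

A group $N$ of class at most two is a Lie ring $\fn$ on the same set, with
$xy=x+y+\frac12[x,y]$ (the Baer correspondence). The same formula makes
$W\otimes\fn$ into a group $N_W$. The algebra $kN$ and the commutative group
algebra $k\fn$ have the same underlying space. So $r$ defines a map
$U(kN)\to N_W$.

\begin{lemma}\label{le:class2}
Let $N$ be a finite group of exponent $p^m$, with $m\ge2$, in which every
element of order less than $p^m$ is central. Then $r\colon U(kN)\to N_W$ is a
homomorphism.
\end{lemma}

\begin{proof}
We have $p\fn\subseteq\fn[p^{m-1}]$, so the bracket factors through the
elementary abelian group $\bar\fn=\fn/\fn[p^{m-1}]$. Write it as
$[x,y]=\sum\beta_i(x,y)z_i$, with $z_i\in\fn[p]$ and $\beta_i$ alternating forms
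on $\bar\fn$. Denote the product of $kN$ by $*$, and that of $k\fn$ by
juxtaposition. Expanding bilinearly gives
\[ u*v\equiv uv\prod_i\bigl(1+\tfrac12(z_i-1)f_i\bigr)\pmod{I^2},\qquad
f_i=\beta_i(u^{-1}\partial u,v^{-1}\partial v). \]
By Lemma~\ref{le:r}(i), it suffices to show that
$\tau(f_i^p)=\beta_i(r(u),r(v))$.

Now $\tau(f_i^p)$ is the $p$th power of the identity coefficient of $f_i$ in
$k\fn_1$, where $\fn_1=\fn/\fn[p]$. Lift the images of $u$ and $v$ to $W\fn_1$,
and write their logarithmic derivatives as $\sum g\otimes a_g$ and
$\sum g\otimes a'_g$, with $a_g,a_g'\in W\otimes\fn_1$. The coefficient in
question is $\sum_g\beta_i(a_g,a'_{-g})$.

For $\lambda,\mu\in\Hom(\fn_1,\bZ/p^{m-1})$, the derivations
$g\mapsto\lambda(g)g$ and $g\mapsto\mu(g)g$ commute. Hence
$\mu(g)\lambda(a_g)=\lambda(g)\mu(a_g)$. If $g\ne0$, we may choose $\mu$ with
$\mu(g)\ne0$, and we see that $\lambda(g)=0$ implies
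$\lambda(a_g)\equiv0$ modulo $p$. The $\lambda$ with $\lambda(g)=0$ form a
subgroup with cyclic quotient. Their reductions therefore span a subspace of
codimension at most one in the dual of $\bar\fn$. So the images of $a_g$ and
$a'_{-g}$ in $k\otimes\bar\fn$ lie on one line, and only $g=0$ contributes to the
sum. Finally, Lemma~\ref{le:r}(ii) for $\fn_1$ and for $\fn$ shows that $r(u)$
and $r(v)$ have images $\Fr(a_0)$ and $\Fr(a_0')$ in $k\otimes\bar\fn$.
\end{proof}

Next we recall the integral logarithm. For a finite $p$-group $P$, let $\Phi$
be the $\Fr$-semilinear map on $W[\cC(P)]$ with $\Phi[g]=[g^p]$. Then
$\Gamma=(1-p^{-1}\Phi)\log$ is a homomorphism from $1+\mathrm{rad}(WP)$ to
$W[\cC(P)]$, natural in $P$. This is \cite[Theorem~6.2]{Ol} for finite residue
fields, and extends to $W$ by continuity. By passing to the limit we obtain
$\Gamma$ for pro-$p$ groups. It kills commutators and maps $1+pW[[P]]$ into the
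image of $p-\Phi$.

For $\mu\in\Hom(P,k)$, let $D_\mu$ be the derivation of $\Omega(P)$ with
$D_\mu(g)=\mu(g)g$.

\begin{lemma}\label{le:log}
Let $P$ be an analytic group with unique roots and centre $Z$. Let
$u\in U(\Omega(P))$, and suppose that $u^{p^e}=cv$ for some $e$, where $c$ is a
product of commutators in $U(\Omega(P))$ and $v\in U(\Omega(Z))$.
\begin{enumerate}
\item[(i)] If $v=1$ and $u$ is central, then $u\in Z$.
\item[(ii)] If $\mu\in\Hom(P,k)$ vanishes on $Z$, then the image of
$D_\mu(u)u^{-1}$ in $k[[\cC(P)]]$ is a multiple of $[1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $p$th power map is injective on $\cC(P)$, and the preimage of $Z$ is $Z$. So
$\Phi$ is injective modulo $p$ on each of the torsion-free modules $W[[Z]]$ and
$W[[\cC(P)]]/W[[Z]]$. On each of them, $p-\Phi$ is therefore injective with
torsion-free cokernel. For lifts $\tilde u$ and $\tilde v\in W[[Z]]$ we have
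$p^e\Gamma(\tilde u)\equiv\Gamma(\tilde v)$ modulo the image of $p-\Phi$.

In case (i), take $\tilde u\in W[[Z]]$ and $\tilde v=1$. We obtain
$\Gamma(\tilde u)=(p-\Phi)b$ with $b\in W[[Z]]$. Replacing $\tilde u$ by
$\tilde u\exp(-pb)$, we may assume that $\Gamma(\tilde u)=0$. In $W\bar Z$, for a
finite quotient $\bar Z$ of $Z$, the element $y=\log\tilde u$ satisfies
$\Phi y=py$, which forces $y=0$. So the character values of $\tilde u$ are
$p$-power roots of unity. Its coefficients then lie both in $W$ and in
$\bZ[1/p,\omega]$ for a $p$-power root of unity $\omega$, hence in $\bZ$. Thus
$\tilde u$ is a torsion unit of $\bZ\bar Z$, and it lies in $\bar Z$ by Higman's
theorem. Hence $u\in Z$.

In case (ii) we obtain
$\Gamma(\tilde u)\in W[[Z]]+(p-\Phi)W[[\cC(P)]]$. We may assume that $\mu$ takes
values in $\bF_p$. Then $\mu\cdot\Gamma(\tilde u)\equiv0$ modulo $p$. Work in a
finite quotient of $P$ on which $\mu$ is defined. Let $\omega$ be a primitive
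$p$th root of unity, put $\pi=\omega-1$, and let $\psi$ be the automorphism
$g\mapsto\omega^{\mu(g)}g$. Write $\psi(\tilde u)\tilde u^{-1}=1+\pi y$, so that $y$
reduces to $D_\mu(u)u^{-1}$. Since $\psi$ fixes the image of $\Phi$, we have in
$W[\omega][\cC(P)]$
\[ \pi\mu\cdot\Gamma(\tilde u)\equiv(\psi-1)\Gamma(\tilde u)=\log(1+\pi y)
\equiv\pi(y-y^p)\pmod{\pi^2}. \]
So the image $x$ of $y$ in $k[\cC(P)]$ satisfies $x=\Phi x$. Thus $x=\Phi^nx$ for
all $n$, and $x$ is supported on $[1]$.
\end{proof}

\section{Recovering the grading}\label{se:grading}

Suppose that $A=\Omega(G_1)=\Omega(H_1)$ for analytic groups $G_1$ and $H_1$. Let
$\lambda\colon G_1\to\bF_p$ be a surjective homomorphism with kernel $G_2$, and
put $D=D_\lambda$ and $X_i=\lambda^{-1}(i)$. A derivation $E$ of $A$ corresponds to
the cocycle $g\mapsto E(g)g^{-1}$ of $G_1$ with values in
$A=\bigoplus_ik[[X_i]]$, and inner derivations correspond to coboundaries. This
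gives a decomposition $E=\sum_{i\in\bF_p}E_i$ with $[D,E_i]=iE_i$.

A linear form $\mu$ on $A$ killing $1$ and $J^2$ restricts to a homomorphism on
$H_1$. Let $E^\mu$ be the derivation with $E^\mu(h)=\mu(h)h$ for $h\in H_1$, so
that $\ep E^\mu=\mu$. We extend $\lambda$ to the linear form $\ep D$, and put
\[ D'=E^\lambda,\qquad Y=D'-D. \]
Then $\ep Y=0$, so $Y$ acts on $J/J^2$. Evaluating on $H_1$ gives
$\mu D'=\ep DE^\mu$. Therefore
\begin{equation}\label{eq:muY}
\mu Y=\ep[D,E^\mu]=\sum_{i\ne0}i\,\ep E^\mu_i.
\end{equation}

\begin{lemma}\label{le:conj}
Suppose that $Y_i$ is inner for all $i\ne0$, and that $Y$ is nilpotent on
$J/J^2$. Then there is a unit $u$ with $D'(uxu^{-1})=uD(x)u^{-1}$ for all
$x\in A$. In particular $u\Omega(G_2)u^{-1}=\Omega(H_2)$, where $H_2$ is the kernel
of $\lambda$ on $H_1$, and $|H_1:H_2|=p$.
\end{lemma}

\begin{proof}
Write $D'=F+\ad\,b$ with $F=D+Y_0$. The derivation $Y_0$ commutes with $D$,
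satisfies $\ep Y_0=0$, and is nilpotent on $J/J^2$. So it is topologically
nilpotent. Both $D$ and $Y_0$ preserve the ideal $\fm$ generated by the $g-1$
with $g\in G_2$. Put $T(x)=F(x)+bx=D'(x)+xb$. Then
\[ T(xy)=D'(x)y+xT(y)=T(x)y+xF(y), \]
and the same holds for the $p^n$th powers of $T$, $D'$ and $F$.

On each finite dimensional quotient $A/\fm^j$, and for $n$ sufficiently
divisible, these powers are the semisimple part $T_s$ of $T$, and $D'$ and $D$.
Since $T_s$ is diagonalisable on each quotient, it has an eigenvector $u\in A$
outside $J$, with eigenvalue $\kappa$ say. For $x'=uxu^{-1}$ we obtain
\[ D'(x')u+\kappa x'u=T_s(x'u)=T_s(ux)=\kappa ux+uD(x). \]
This proves the first statement. The second follows on comparing the
eigenvalues and the kernels of $D$ and $D'$.
\end{proof}

\begin{lemma}\label{le:cases}
The hypotheses of Lemma~\ref{le:conj} hold in each of the following cases.
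\begin{enumerate}
\item[(a)] Every small element of $G_1$ lies in $G_2$. In this case every small
element of $H_1$ lies in $H_2$.
\item[(b)] The group $G_1=SC$ is as in Proposition~\ref{pr:small}(iii), we have
$\lambda(\sigma)=1$ and $\lambda(a)=\lambda(C)=0$, and $H_1$ has unique roots.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{le:orbits}, the component $E_i$ is inner for every derivation
$E$ and every $i\ne0$. So $Y$ is zero on $J/J^2$ by \eqref{eq:muY}. Moreover $D$
has no non-zero eigenvalue on the centre of $A$ or on the space of outer
derivations. The same then holds for its conjugate $D'$. The last assertion
follows from Lemma~\ref{le:orbits} for $H_1$.

(b) Put $c=[a,\sigma]=a^{1-s}\zeta^{-1}$. Then $\sigma c\sigma^{-1}=c^s$, so the
derived subgroup of $S$ is $\langle c\rangle$, and $\langle c\rangle\cap C=1$. Fix
$i\ne0$ and put $X=X_i$. For $g\in X$ the commutator $[a,g]$ generates
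$\langle c\rangle$. So $\langle a\rangle$ acts freely on $X$, and its orbits are
cosets of $\langle c\rangle$. Hence $a-1$ is injective on $k[[X]]$, with cokernel
$k[[X/\langle c\rangle]]$.

Let $\delta\colon G_1\to k[[X]]$ be a cocycle, and let $\bar\delta$ be the image of
$\delta(a)$ in this cokernel. For $x\in C$ we have
$(a-1)\delta(x)=(x-1)\delta(a)$, so $\bar\delta$ is $C$-invariant. Since $C$ has
unique roots, the finite $C$-orbits on $X/\langle c\rangle$ are the points of
$(X\cap SZ(C))/\langle c\rangle$. So $\bar\delta$ is supported on these points, and
each of them is a conjugacy class of $G_1$. We draw two conclusions.
\begin{enumerate}
\item[(1)] We have $\ep\delta(C)=0$. Indeed, after adding a coboundary,
$\delta(a)$ is supported on $SZ(C)$, and then $\delta(C)=0$.
\item[(2)] If $\delta(a)$ maps to zero in $k[[\cC(G_1)]]$, then $\delta$ is a
coboundary. Indeed $\bar\delta=0$, so we may assume that $\delta(a)=0$. Then
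$\delta$ vanishes on the normal subgroup $\langle a\rangle\Delta$. Its values are
fixed by $a$, and so are zero.
\end{enumerate}

The centre of $A$ is $\Omega(Z(G_1))=\Omega(Z(H_1))$. It is killed by $D$, so
$\lambda$ vanishes on $Z(H_1)$. Some $p$-power of $a$ lies in
$\langle c\rangle\Delta$, and every element of $\langle c\rangle$ is a commutator.
Thus Lemma~\ref{le:log}(ii) applies to the group $H_1$ and the unit $a$. Both
$k[[\cC(H_1)]]$ and $k[[\cC(G_1)]]$ are the quotient of $A$ by the closed span of
the additive commutators. Since $\ep Y=0$, the element
$Y(a)a^{-1}=D'(a)a^{-1}$ maps to zero in this quotient. Hence $Y(a)\in J^2$, and
$Y_i$ is inner for $i\ne0$ by (2).

By (1) and \eqref{eq:muY} we also have $Y(C)\subseteq J^2$. Taking $\mu=\lambda$ in
\eqref{eq:muY} gives $\lambda Y=0$. So on $J/J^2$ the map $Y$ takes values in
the kernel of $\lambda$ and vanishes on that kernel. Its square is zero.
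\end{proof}

Let $L$ and $K$ be normal subgroups of $H$ and $G$. We call an isomorphism
$\alpha\colon\Omega(H)\to\Omega(G)$ \emph{graded} for $(L,K)$ if
$\alpha(\Omega(L))=\Omega(K)$ and $\alpha(H)\subseteq\Omega(K)^\times G$. It then
induces an isomorphism $H/L\cong G/K$. We write $\alpha^{\Fr}$ for
$\Fr\circ\alpha\circ\Fr^{-1}$, where $\Fr$ acts on coefficients.

\begin{prop}\label{pr:graded}
Let $G$ and $H$ be analytic, and let $\alpha_0\colon\Omega(H)\to\Omega(G)$ be an
isomorphism defined over $\bF_p$.
\begin{enumerate}
\item[(i)] Some conjugate of $\alpha_0$ by a unit is graded for $(R(H),R(G))$.
\item[(ii)] Suppose that $p$ is odd and that neither group has a non-trivial
finite normal subgroup. Let $K\le G$ be as in Proposition~\ref{pr:small}. Then
some conjugate $\alpha$ of $\alpha_0$ is graded for $(L,K)$, where $L\le R(H)$ has
class at most two. Moreover $\alpha^{\Fr}$ is the conjugate of $\alpha$ by an
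element of $\Omega(K)^\times G$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Choose open normal subgroups $G=G^0>G^1>\cdots$, each of index $p$ in the one
before, with intersection $R(G)$. By Lemmas~\ref{le:conj}
and~\ref{le:cases}(a), there are subgroups $H^n\ge R(H)$ and normalised units
$v_n$, with $v_{n+1}\in\Omega(G^n)v_n$, such that
$v_n\alpha_0(\Omega(H^n))v_n^{-1}=\Omega(G^n)$. The closed affine subspaces
$U(\Omega(G^n))v_n$ are nested. By linear compactness they have a common point.
Conjugating by it, we obtain $\alpha$ with
$\alpha(\Omega(H^n))=\Omega(G^n)$ for all $n$.

The left ideal of $\Omega(G)$ generated by the radical of $\Omega(G^n)$ is
two-sided, so $H^n$ is normal in $H$. Each $\alpha(h)$ therefore normalises every
$\Omega(G^n)$. By Lemma~\ref{le:normaliser} it lies in
$\Omega(G^n)^\times G$ for all $n$, and so in $\Omega(R(G))^\times G$. Thus $\alpha$
is graded for $(\bigcap H^n,R(G))$.

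In particular, $\alpha_0$ maps the kernel of $\Omega(H)\to\Omega(H/R(H))$ into the
corresponding kernel for $G$. By symmetry it maps it onto that kernel. Hence
$\bigcap H^n=R(H)$.

(ii) Repeat the argument inside $\Omega(R(G))$, with a second chain consisting of
the preimages of the groups $p^n\bZ_p^\Lambda$. These are normal in $G$, and their
intersection is $K$. We pass from one to the next by $|\Lambda|$ applications of
Lemma~\ref{le:cases}(b), which applies because $R(H)$ has unique roots.
Lemma~\ref{le:normaliser} applies because an element of $R(G)\setminus K$ has an
infinite orbit under one of the groups $\langle a\rangle\le K$. We obtain $\alpha$,
graded for $(L,K)$ with $L\le R(H)$.

The quotient of $\Omega(K)$ by the ideal generated by the radical of its centre
is $\Omega(K/Z(K))$, which is commutative. The same description holds for $L$,
so $L/Z(L)$ is abelian.

Finally, if $\alpha$ is the conjugate of $\alpha_0$ by $v$, then $\alpha^{\Fr}$ is the
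conjugate of $\alpha$ by $\Fr(v)v^{-1}$. This unit normalises the algebra of each
member of both chains. By Lemma~\ref{le:normaliser} it lies in
$\Omega(K)^\times G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rigid}]
Here $R(G)=1$. By Proposition~\ref{pr:graded}(i), there are an isomorphism
$\theta\colon H\to G$ and $v\in U(\Omega(G))$ with $v\alpha_0(h)=\theta(h)v$ for all
$h\in H$. Applying $t\colon k\to\bF_p$ to the coefficients of $v$ gives a unit of
$\bF_p[[G]]$ satisfying the same equations.

If a unit normalises $G$, then it normalises the algebra of each open
characteristic subgroup. By Lemma~\ref{le:normaliser} it lies in $k^\times G$. So
the map $\Out(G)\to\Out(\bF_p[[G]])$ is also injective.
\end{proof}

\section{The Cayley transform}\label{se:cayley}

We keep the hypotheses and notation of Proposition~\ref{pr:graded}(ii), and
identify $H/L$ and $G/K$ with one group $Q$. If $K=1$ then $G\cong H$, so we
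assume that $K\ne1$.

Let $Z\le K$ consist of the elements having a $p$-power in $[K,K]$. It is
central in $K$, and $A_G=K/Z$ is a $\bZ_p$-lattice. Define $Z_H$ and $A_H=L/Z_H$
in the same way. Every element of $[L,L]$ is a finite product of commutators.
So Lemma~\ref{le:log}(i) shows that $\alpha(Z_H)\le Z(K)$, and passing to
$\Omega(K/[K,K])$ shows that $\alpha(Z_H)\le Z$. By symmetry $\alpha$ restricts to
a group isomorphism $Z_H\to Z$. This is $Q$-equivariant, and we use it to
identify the two groups. The commutator maps are then alternating forms $b_G$
on $A_G$ and $b_H$ on $A_H$, with values in $Z$.

The map $\alpha$ induces a $Q$-equivariant isomorphism
$\bar\alpha\colon\Omega(A_H)\to\Omega(A_G)$. Put $V_G=A_G/pA_G$ and
$V_H=A_H/pA_H$, and let $V_G^i$ and $V_H^i$ be their radical series as
$\bF_pQ$-modules. Let $\phi\colon k\otimes V_H\to k\otimes V_G$ be the map induced by
$\bar\alpha$ on $J/J^2$. We call a $Q$-homomorphism $\theta\colon A_H\to A_G$
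\emph{admissible} if $\phi-\theta$ takes values in $k\otimes V_G^1$. In that case
$\theta$ and $\phi+\theta$ are isomorphisms, by Nakayama's lemma.

\begin{lemma}\label{le:admissible}
Admissible maps exist.
\end{lemma}

\begin{proof}
By the last part of Proposition~\ref{pr:graded}(ii), we have $\phi^{\Fr}=g\phi$
for some $g\in G$. So the map induced by $\phi$ on $Q$-coinvariants is defined
over $\bF_p$. For each $m$, the formula $x\mapsto t\,r(\bar\alpha(x))$ defines a
$Q$-homomorphism $A_H\to A_G/p^mA_G$. By Lemma~\ref{le:r}(ii) it agrees with
$\phi$ on coinvariants modulo $p$. Now let $m\to\infty$ and use compactness.
\end{proof}

Consider the group
\[ P=(H\times_QG)/\{(z,z):z\in Z\}. \]
It acts on $M=\Omega(K)$ by $(h,g)\cdot y=\alpha(h)yg^{-1}$. Let $E$ be the image
of $L\times K$ in $P$, and embed $Z$ in $E$ by $z\mapsto(z,1)$. Then
$E/Z=A_H\oplus A_G$, and the commutator map of $E$ is
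\[ B((x,y),(x',y'))=b_H(x,x')-b_G(y,y'). \]

For admissible $\theta$, let $N\le E$ be the preimage of
$\{(x,-\theta x):x\in A_H\}$. This is a normal subgroup of $P$. We identify $N/Z$
with $A_H$. The commutator map of $N$ is then
\[ \beta_\theta(x,x')=b_H(x,x')-b_G(\theta x,\theta x'). \]

\begin{lemma}\label{le:cocycle}
The module $M$ is free over $\Omega(N)$ on the generator $1$. For $\pi\in P$,
define $u_\pi\in U(\Omega(N))$ by $\pi\cdot1=u_\pi\cdot1$. Then
\begin{equation}\label{eq:cocycle}
u_{\pi\pi'}={}^\pi u_{\pi'}\,u_\pi,\qquad u_n=n\quad(n\in N).
\end{equation}
If $\xi\in E$ has image $(x,\theta x)$ in $E/Z$, then the image of $u_\xi-1$ in
the space $J/J^2=k\otimes V_H$ of $\Omega(N/Z)$ lies in $k\otimes V_H^1$.
\end{lemma}

\begin{proof}
Both $\Omega(N)$ and $M$ are topologically free over $\Omega(Z)$. Modulo the
radical of $\Omega(Z)$, the map $y\mapsto y\cdot1$ is the algebra homomorphism
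$\Omega(A_H)\to\Omega(A_G)$ given by $x\mapsto\bar\alpha(x)\theta(x)$. This is an
isomorphism, since it induces $\phi+\theta$ on $J/J^2$. So $M$ is free on $1$, and
\eqref{eq:cocycle} follows from the definition. The image of $\xi\cdot1$ in
$\Omega(A_G)$ is $\bar\alpha(x)\theta(x)^{-1}$. Hence the image of $u_\xi-1$ is
$(\phi+\theta)^{-1}(\phi-\theta)x$, which lies in $k\otimes V_H^1$.
\end{proof}

\begin{prop}\label{pr:isometry}
There is an admissible $\theta$ with $\beta_\theta=0$.
\end{prop}

\begin{proof}
The admissible maps form a compact set. So it is enough to achieve
$\beta_\theta\equiv0$ modulo $p^nZ$ for every $n$. Suppose that this holds for
$\beta=\beta_\theta$ and some $n\ge0$. Then $p^{-n}\beta$ induces a form on $V_H$ with
values in $Z/pZ$. Call its \emph{depth} the least $j\ge0$ such that it vanishes
on $V_H^i\times V_H^{i'}$ whenever $i+i'\ge j$. Depth zero means that
$\beta\equiv0$ modulo $p^{n+1}Z$. We show that a positive depth can be decreased
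by changing $\theta$.

Take $m\ge n+2$, and let $\bar N$ be the quotient of $N$ corresponding to the
Lie ring $\fn/(p^m\fn+p^{n+1}Z)$. Its additive group is
$A_H/p^mA_H\oplus Z/p^{n+1}Z$. The elements of order less than $p^m$ form the
image of $p\fn+Z$, and are central. So Lemma~\ref{le:class2} gives a
$P$-equivariant homomorphism $r\colon U(\Omega(N))\to\bar N_W$.

For $\xi\in E$ put $w_\xi=r(u_\xi)$. By \eqref{eq:cocycle}, the map
$\xi\mapsto w_\xi$ is additive and $Q$-equivariant modulo $W\otimes Z$. Taking
$\xi=(x,\theta x)$, we obtain a $Q$-homomorphism
$\nu\colon A_H\to W\otimes A_H/p^mA_H$ with $w_\xi=(\nu x,-\theta\nu x)$ modulo
$W\otimes Z$. By Lemmas~\ref{le:r}(ii) and~\ref{le:cocycle}, its reduction modulo
$p$ takes values in $k\otimes V_H^1$. Being equivariant, it maps $V_H^i$ into
$k\otimes V_H^{i+1}$ for all $i$.

For $\xi,\xi'\in E$, equation \eqref{eq:cocycle} gives
${}^\xi u_{\xi'}\,u_\xi={}^{\xi'}u_\xi\,u_{\xi'}\,[\xi,\xi']$. Apply $r$, and write
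$w=w_\xi$ and $w'=w_{\xi'}$. In $W\otimes Z/p^{n+1}Z$ we find that
\[ B(\xi,w')+\tfrac12B(w',w)=B(\xi',w)+\tfrac12B(w,w')+B(\xi,\xi'), \]
that is, $B(\xi-w,\xi'-w')=0$. For $\xi=(x,\theta x)$ and $\xi'=(x',\theta x')$ this
says
\[ b_H\bigl((1-\nu)x,(1-\nu)x'\bigr)=
b_G\bigl(\theta(1+\nu)x,\theta(1+\nu)x'\bigr). \]
Putting $\Sigma=b_H+\theta^*b_G$, we can rewrite it as
\begin{equation}\label{eq:newton}
\beta(x,x')+\beta(\nu x,\nu x')=\Sigma(\nu x,x')+\Sigma(x,\nu x').
\end{equation}

Let $\nu_1=t\nu$, an equivariant endomorphism of $A_H/p^mA_H$. Modulo $p$ it also
raises the radical filtration. Define
\[ \beta_1(x,x')=b_H\bigl((1-\nu_1)x,(1-\nu_1)x'\bigr)-
b_G\bigl(\theta(1+\nu_1)x,\theta(1+\nu_1)x'\bigr). \]
Expanding, and applying $t$ to \eqref{eq:newton}, we obtain
\[ \beta_1(x,x')\equiv\beta(\nu_1x,\nu_1x')-t\,\beta(\nu x,\nu x')\pmod{p^{n+1}Z}. \]
So $\beta_1$ is divisible by $p^n$ and has smaller depth than $\beta$.

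Letting $m\to\infty$, compactness gives an equivariant endomorphism $\nu_1$ of
$A_H$ itself with this property, whose reduction takes values in $V_H^1$. The
Cayley transform
\[ \theta'=\theta(1+\nu_1)(1-\nu_1)^{-1} \]
is admissible. Its form $\beta_{\theta'}$ is the pullback of $\beta_1$ along the
$Q$-automorphism $(1-\nu_1)^{-1}$, and so has smaller depth than $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Ardakov and Brown \cite[Theorem~A]{AB}, the algebra $\bF_p[[G]]$ is prime if
$G$ has no non-trivial finite normal subgroup. In general, the largest finite
normal subgroup gives a nilpotent ideal with prime quotient, which is therefore
the prime radical. So it suffices to prove the first statement, and we are in
the situation of this section.

Choose $\theta$ as in Proposition~\ref{pr:isometry}. Then $N$ is abelian. For each
$m$, the map $\pi\mapsto t\,r(u_\pi)$ is a cocycle $P\to N/p^mN$. It restricts to the
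quotient map on $N$. Modulo $pN+Z$, it sends the elements $(x,\theta x)$ into
$V_H^1$. Since $P$ is finitely generated, compactness gives a cocycle
$c\colon P\to N$ which is the identity on $N$ and has the same property.

The zero set of $c$ is a complement to $N$ in $P$. Let $S$ be its preimage in
$H\times_QG$. Then $S$ maps onto $Q$, and $S\cap(Z\times Z)$ is the diagonal. The
image of $S\cap(L\times K)$ in $A_H\oplus A_G$ is
\[ \bigl\{\bigl((1-\nu)x,\ \theta(1+\nu)x\bigr):x\in A_H\bigr\}, \]
where $\nu$ is an equivariant endomorphism of $A_H$ whose reduction takes values
in $V_H^1$. Both $1-\nu$ and $1+\nu$ are invertible, so this is the graph of an
isomorphism $A_H\to A_G$. It follows that both projections $S\to H$ and $S\to G$
are bijective. Hence $G\cong H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:main}]
The category of smooth representations of $G$ has one simple object. The
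endomorphism ring of its injective hull is isomorphic to $\bF_p[[G]]$, which
gives (i).

For each $n$ there are only finitely many isomorphisms
$\bF_p[[H]]/J^n\to\bF_p[[G]]/J^n$. By Theorem~\ref{th:main} and compactness, there
are none for some $n$. For (ii), take $G_0$ and $H_0$ to be the $n$th dimension
subgroups.
\end{proof}

\section{Examples}\label{se:eg}

\begin{example}
Let $p$ be odd. Uniform groups correspond to powerful Lie algebras over
$\bZ_p$, by \cite[Chapter~9]{DDMS}. Theorem~\ref{th:main} says that this integral
Lie algebra is an invariant of the ring $\bF_p[[G]]$, although the associated
graded ring sees only its rank. Wang-Erickson~\cite{WE}, answering a question of
Sorensen~\cite{So}, recovered $\bF_p[[G]]$ from the $A_\infty$-structure on
$H^*(G,\bF_p)$. So that structure determines $G$ as well.
\end{example}

\begin{example}
Suppose that $\fg$ is semisimple and that $G$ acts faithfully on it. If
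$\Ad(g)-1$ had rank one, then $\Ad(g)$ would be a reflection for the Killing
form, and its $(-1)$-eigenspace would be a one-dimensional ideal. So
Theorem~\ref{th:rigid} applies, at every prime. This covers all open pro-$p$
subgroups of $PGL_n(F)$ for a finite extension $F$ of $\mathbb{Q}_p$, including the
pro-$p$ Iwahori subgroups.
\end{example}

\begin{example}
Let $p$ be odd, and let $G$ be the Heisenberg group over $\bZ_p$, generated by
$x$ and $y$ with $[x,y]$ central. For any $f\in U(\bF_p[[\langle y\rangle]])$, the
assignment $x\mapsto xf$, $y\mapsto y$ extends to an automorphism of
$\bF_p[[G]]$. If $f\notin\langle y\rangle$, then the induced automorphism of the
group algebra of $G/[G,G]$ does not preserve the group. So the automorphism is
not conjugate to one of $G$. Here $K=G$, Section~\ref{se:grading} gives no
information, and the isomorphism of groups comes entirely from
Section~\ref{se:cayley}.
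\end{example}

\end{document}
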